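\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{problem}[lem]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\dTV}{d_{\mathrm{TV}}}

\begin{document}

\title{The query complexity of relations between permutations}
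\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite system of relations $E$ defines a property testing problem: decide, with few queries, whether given permutations of $\{1,\dots,n\}$ satisfy $E$ or are far from all permutations that do. Becker, Lubotzky and Mosheiff asked which systems can be tested with a constant number of queries, whether this is decidable, and whether the systems that fail their criterion can be tested with $o(n)$ queries.

We construct a fixed system that requires $\Omega(n)$ queries, even when the permutations may be corrected by adding any number of points. The group it presents has property (T) and is built from expander codes. We deduce that testability is undecidable, and that no algorithm can even separate the systems of constant query complexity from those of linear query complexity.

In the other direction, we give a one-sided tester for every system with property $(\tau)$. It makes $\widetilde O(\sqrt{n\log(2s(n))})$ queries, where $s(n)$ counts the subgroups of index at most $n$. In particular, the relations of $\SL_3\ZZ$ can be tested with $\widetilde O(\sqrt n)$ queries. We also show that they cannot be tested with $n^{o(1)}$ queries.
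\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the cost of checking that given permutations satisfy a fixed system of relations $E$. The permutations act on $[n]=\{1,\dots,n\}$ and are read one entry at a time. A tester has to accept solutions of $E$ and reject tuples that are $\eps$-far from every solution. We write $q_E(\eps,n)$ for the least number of queries that suffices (Definition \ref{def:tester}). Reading the whole input shows that $q_E(\eps,n)=O_E(n)$.

For $E=\{\mathsf{XY=YX}\}$, the number of queries can be made independent of $n$ \cite{AP,BM}. Becker, Lubotzky and Mosheiff \cite{BLM} call such systems \emph{testable}, and study them through the group $\Gamma(E)$ presented by $E$. They prove that $E$ is testable if $\Gamma(E)$ is amenable. They also prove that $E$ is not testable if $\Gamma(E)$ has property $(\tau)$ and infinitely many finite quotients. An example of the second kind is the Steinberg presentation $E_3$ of $\SL_3\ZZ$, whose generators are the six elementary matrices.

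Two basic questions are left open in \cite[\S2.2.1 and \S2.2.3]{BLM}. Can one decide whether a given system is testable? Can $E_3$, or any other system covered by the negative theorem, be tested with $o(n)$ queries? We answer both.

Our main negative theorem says that, for some systems, reading the whole input is optimal up to a constant factor.

\begin{thm}[Main negative theorem]\label{thm:linear}
There are a finite system $E$ and $\eps_0>0$ such that $\Gamma(E)$ has property \textup{(T)} and infinitely many finite quotients, and
\[
q_E(\eps_0,n)>n/16\qquad\text{for all }n\ge28 .
\]
The bound holds even for testers that only have to reject $\eps_0$-remote inputs.
\end{thm}

An input is \emph{remote} if it stays far from all solutions when one may add any number of points (Definition \ref{def:remote}). The bound covers adaptive testers with two-sided error. At the price of smaller constants, $\Gamma(E)$ may also be taken to be hyperbolic (Proposition \ref{prop:hyp}).

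The next theorem shows that even the two extreme behaviours cannot be told apart effectively.

\begin{thm}[Testability is undecidable]\label{thm:undecidable}
There is a computable sequence of finite systems $(F_j)_{j\ge1}$ such that each $F_j$ satisfies exactly one of the following.
\begin{enumerate}
\item $F_j$ is testable, with $O_j(1/\eps)$ queries.
\item There are $\eps,c>0$ such that $q_{F_j}(\eps,n)\ge cn$ for all large $n$.
\end{enumerate}
No algorithm decides, given $j$, which case holds.
\end{thm}

Our main positive theorem says that, under property $(\tau)$, such hardness can only come from an abundance of solutions. Let $s_E(n)$ be the number of subgroups of index at most $n$ in $\Gamma(E)$.

\begin{thm}[Main positive theorem]\label{thm:positive}
If $\Gamma(E)$ has property $(\tau)$ then, for $0<\eps<1$ and $n\ge2$,
\[
q_E(\eps,n)=O_E\Bigl(\eps^{-2}\log\tfrac2\eps\cdot\sqrt{n\log\bigl(n\,s_E(n)\bigr)}\cdot\log^{3/2}n\Bigr).
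\]
The tester always accepts solutions.
\end{thm}

Thus $o(n)$ queries suffice whenever $\log s_E(n)=o(n/\log^3n)$. By Theorem \ref{thm:linear}, some restriction on $s_E$ is necessary. For $\SL_m\ZZ$ with $m\ge3$, one has $\log s_E(n)=O(\log^2n)$ \cite{Lub}. This gives the upper bound in our last theorem.

\begin{thm}\label{thm:SL3}
For every $\eps>0$ we have $q_{E_3}(\eps,n)=O_\eps(\sqrt n\log^{5/2}n)$. There are $\eps_1,c>0$ such that $q_{E_3}(\eps_1,n)\ge cn^{1/8}/\log n$ for infinitely many $n$.
\end{thm}

\subsection{The framework, in graph-theoretic terms}

We follow \cite{BLM}. Let $S$ be a finite alphabet, $d=|S|$ and $S^\pm=S\cup S^{-1}$. A \emph{system of relations} $E$ is a finite set of equations between words over $S^\pm$, and $\Gamma(E)=\langle S\mid E\rangle$.

An \emph{$S$-graph} is a finite set with one permutation for each $s\in S$. We draw an $s$-labelled edge from $x$ to $sx$. A \emph{solution} of $E$ is an $S$-graph whose permutations satisfy $E$, that is, a finite $\Gamma(E)$-set. For $S$-graphs $G,G'$ on $[n]$, put
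\[
d^{\mathrm H}(G,G')=\tfrac1n\bigl|\{(x,s)\in[n]\times S: s_Gx\ne s_{G'}x\}\bigr| .
\]
The graph $G$ is \emph{$\eps$-far} if $d^{\mathrm H}(G,G')\ge\eps$ for all solutions $G'$ on $[n]$.

\begin{defn}\label{def:tester}
A \emph{query} asks for $s_Gx$, where $x\in[n]$ and $s\in S^\pm$. A \emph{tester} is a randomized, possibly adaptive, algorithm that accepts each solution on $[n]$, and rejects each $\eps$-far graph on $[n]$, with probability at least $0.99$. We let $q_E(\eps,n)$ be the least worst-case number of queries of a tester.
\end{defn}

Let $f$ be a partial injection from an $S$-graph $Y$ to an $S$-graph $Z$. For $s\in S^\pm$, a vertex $y$ is \emph{$s$-faithful} if $f(y)$ and $f(sy)$ are defined and $f(sy)=sf(y)$. A \emph{fault} of $f$ is a pair $(y,s)$ with $s\in S$, where $y$ is in the domain of $f$ and is not $s$-faithful.

\begin{defn}\label{def:remote}
An $S$-graph $G$ with $n$ vertices is \emph{$\eps$-remote} if every injection of $G$ into a solution, of any size, has at least $\eps n$ faults.
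\end{defn}

An $\eps$-remote graph is $\eps$-far. Remoteness corresponds to the most permissive of the flexible models in \cite{BLM2}.

\subsection{The \texttt{Walk and Embed} algorithm}

A \emph{random letter} is the identity with probability $1/2$, and is otherwise uniform in $S^\pm$. A \emph{random word} of length $L$ is a product of $L$ independent random letters. The tester behind Theorem \ref{thm:positive} is the following.

\begin{algorithm}[H]
\caption{\texttt{Walk and Embed} for $E$, with parameters $k,t,L$. \textbf{Input:} an $S$-graph $G$ on $[n]$.}
\begin{algorithmic}[1]
\State Sample $x_1,\dots,x_k\in[n]$ uniformly and independently.
\State From each $x_j$, follow $t$ independent random words of length $L$.
\If{the explored subgraph embeds, preserving edge labels, in a solution with $n$ vertices}
\State Accept.
\Else\State Reject.
\EndIf
\end{algorithmic}
\end{algorithm}

It makes at most $ktL$ queries and never rejects a solution. We do not try to make its running time small.

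\subsection{Overview}

Section \ref{sec:survey} discusses earlier work and what remains open. Section \ref{sec:groups} proves a rigidity lemma and constructs the Kazhdan group that we need. Theorems \ref{thm:linear} and \ref{thm:undecidable} are proved in Sections \ref{sec:linear} and \ref{sec:undecidable}. Section \ref{sec:WE} analyzes \texttt{Walk and Embed}, and Section \ref{sec:SL3} proves the lower bound in Theorem \ref{thm:SL3}.

\section{A survey of previous work and directions for further research}\label{sec:survey}

\subsection{Previous work}

\subsubsection{Non-testable systems}
Becker and Lubotzky \cite{BL} observed that deleting one point from a large transitive action of a Kazhdan group gives an almost-action that cannot be corrected. The negative theorem of \cite{BLM} develops this idea; see also \cite{BLM2}. That construction says nothing about the flexible model, since the point can be put back. Systems that are not flexibly testable, such as $\{\mathsf{XZ=ZX},\mathsf{YZ=ZY}\}$, are obtained in \cite{BLM} from work of Ioana \cite{Io}.

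These results show that $q_E(\eps,n)$ is unbounded, and state no rate. We know of no earlier linear lower bound for a system of relations, and of no earlier sublinear tester for a non-testable one.

\subsubsection{Linear lower bounds in property testing}
Linear lower bounds are known for bounded-degree constraint satisfaction \cite{BOT} and for membership in random LDPC codes \cite{BHR}. Our proof uses a linear-algebraic hiding argument in the spirit of \cite{BHR}. Two obstacles prevent a direct transfer.

First, the constraint graph is part of our input. A violated check might be repaired by moving a few edges or by adding points. We prevent this by proving that the relations of a suitable Tanner code \cite{Tan,SS} already yield a group with property (T). The proof combines the distance argument of Sipser and Spielman with the classical method of invariant measures on a dual group (see \cite{Bur}). Its last step is a simple case of a known principle for nilpotent subgroups \cite{EJ,CWS}.

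Second, a single finite system must serve for all $n$, so its checks cannot be chosen at random for each $n$. We get around this with one \emph{bilinear} relation between two codewords. The first codeword then supplies random linear checks on the second.

\subsubsection{Classification}
For a finite constraint satisfaction template, sublinear testability in the bounded-degree model was recently shown to be equivalent to bounded width; see Yoshida \cite{Yo} and the lower bound of Fei cited there. Theorem \ref{thm:undecidable} shows that systems of relations admit no effective criterion of this kind. It rests on a theorem of Bridson and Wilton \cite{BW}.

\subsubsection{Upper bounds}
\texttt{Walk and Embed} combines collisions of random walks, as in Goldreich and Ron \cite{GR}, with a union bound over hypotheses, as in \cite{BEHW}. The lower bound for $E_3$ is modelled on generic group arguments \cite{Shoup}.

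\subsection{Directions for further research}

Theorem \ref{thm:undecidable} does not exclude a non-computable geometric characterization of testability, and we do not find one. We also do not determine the exact exponent for $E_3$.

\begin{problem}
What is the exponent of $n$ in $q_{E_3}(\eps,n)$? Which exponents occur for finite systems?
\end{problem}

\begin{problem}
Does Theorem \ref{thm:positive} hold without property $(\tau)$?
\end{problem}

The system in Theorem \ref{thm:linear} is very large, and we do not list its relations.

\begin{problem}
Can a single relation require $\Omega(n)$ queries?
\end{problem}

\section{The connection to group theory}\label{sec:groups}

We refer to \cite{BHV} for property (T). Let $h(E)$ be the infimum of the Cheeger constants of the connected solutions of $E$. The group $\Gamma(E)$ has property $(\tau)$ if and only if $h(E)>0$. Property (T) implies $(\tau)$, and it passes to quotients. We use the following theorem of Shalom.

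\begin{fact}[{\cite[Theorem 6.7]{Sh}}]\label{fact:shalom}
If a group generated by a finite set $S$ has property \textup{(T)}, then there is a finite system $E$ over $S^\pm$, all of whose relations hold in that group, such that $\Gamma(E)$ has property \textup{(T)}.
\end{fact}

\subsection{Rigidity of finite actions}

The following lemma is a version of the arguments in \cite{BL} and \cite[\S4]{BLM}. The product $Y\times Z$ carries the diagonal action.

\begin{lem}\label{lem:rigid}
Let $Y,Z$ be solutions of $E$ with $Y$ connected. Let $D\subseteq Y\times Z$ be the graph of a partial injection $f$. Then $Y$ is isomorphic to a connected component of $Z$ if either of the following holds.
\begin{enumerate}
\item Some connected component $O$ of $Y\times Z$ satisfies $|D\cap O|>|O|/2$.
\item $f$ has fewer than $h(E)|D|/2$ faults.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The projections map $O$ onto $Y$ and onto a component of $Z$. Each has fibres of constant size, and $D$ meets each fibre at most once. So both fibre sizes are $1$.

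(2) Faults correspond to edges leaving $D$. Since each generator is a permutation, equally many edges enter $D$. Hence $D$ has fewer than $h(E)|D|$ boundary edges. Every component of $Y\times Z$ is a connected solution, so some component satisfies (1).
\end{proof}

\subsection{Kazhdan groups from Tanner codes}\label{subsec:tanner}

Let $K=\SL_3\ZZ$ and $\lambda=10^{-6}$. Since $K$ has property (T), a high power of a lazy random walk gives a list $g_1,\dots,g_\Delta\in K$, with repetitions and with $\Delta\ge10^4$, such that
\begin{equation}\label{eq:gap}
\Bigl\|\frac1\Delta\sum_{i=1}^\Delta\pi(g_i)\Bigr\|\le\lambda
\end{equation}
for every unitary representation $\pi$ of $K$ with no nonzero invariant vectors. By the Gilbert--Varshamov bound, there is a linear code $C_0\subseteq\FF_2^\Delta$ with minimum distance at least $2\lambda\Delta$ and codimension $\kappa\le\Delta/1000$.

Let $M$ be the $\FF_2[K]$-module with generators $e_1,\dots,e_\Delta$ and relations
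\[
\sum_ic_ie_i=0,\qquad\sum_ic_i\,g_i^{-1}e_i=0\qquad(c\in C_0^\perp).
\]
Its dual $\widehat M=\Hom(M,\FF_2)$ is a compact group, on which $K$ acts by $(k\chi)(a)=\chi(k^{-1}a)$.

\begin{lem}\label{lem:distance}
Let $\mu$ be a $K$-invariant probability measure on $\widehat M$, and put $\rho=\frac1\Delta\sum_i\mu\{\chi:\chi(e_i)=1\}$. Then $\mu\{\chi\ne0\}\le\rho/(2\lambda^2)$.
\end{lem}

\begin{proof}
By the ergodic decomposition, it suffices to show that $\rho\ge2\lambda^2$ when $\mu$ is ergodic and is not the point mass at $0$.

The vectors $(\chi(e_i))_i$ and $((g_i\chi)(e_i))_i$ both lie in $C_0$. Let $A$ and $B$ be the sets of $\chi$ for which the first and the second vector, respectively, is nonzero. Put $m=\max(\mu(A),\mu(B))$. Then $m>0$, because the translates of the $e_i$ span $M$.

The distance of $C_0$ and the invariance of $\mu$ give $\rho\ge2\lambda m$. On the other hand, $(g_i\chi)(e_i)=1$ implies $\chi\in B$ and $g_i\chi\in A$. Applying \eqref{eq:gap} to the functions of mean zero in $L^2(\mu)$, we get
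\[
\rho\le\frac1\Delta\sum_i\mu(B\cap g_i^{-1}A)\le m^2+\lambda m .
\]
Hence $m\ge\lambda$, and so $\rho\ge2\lambda^2$.
\end{proof}

Let $N$ be the Heisenberg group $M\times M\times(M\otimes_{\FF_2}M)$, with multiplication
\[
(a,b,c)(a',b',c')=(a+a',\;b+b',\;c+c'+a\otimes b').
\]
Note that $[(a,0,0),(0,b,0)]=(0,0,a\otimes b)$. The group $K$ acts diagonally on $N$, and we put $\Lambda=N\rtimes K$. Let $S$ consist of the elementary generators of $K$ and the elements
\[
\alpha_i=(e_i,0,0),\qquad\beta_i=(0,e_i,0)\qquad(1\le i\le\Delta).
\]
Then $S$ generates $\Lambda$.

\begin{prop}\label{prop:T}
The group $\Lambda$ has property \textup{(T)}.
\end{prop}

\begin{proof}
Let $\pi$ be a unitary representation of $\Lambda$ with almost invariant vectors, and fix $0<\theta<\lambda/18$. Since $K$ has property (T), there is a $K$-invariant unit vector $\xi$ that each $\alpha_i$ and $\beta_i$ moves by at most $\theta$.

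Let $\mu$ be the spectral measure of $\xi$ for the subgroup $M\times0\times0$. It is $K$-invariant, and
\[
\|\pi(a,0,0)\xi-\xi\|^2=4\mu\{\chi:\chi(a)=1\}\qquad(a\in M).
\]
By Lemma \ref{lem:distance}, $\mu\{\chi\ne0\}\le\theta^2/(8\lambda^2)$. So every $(a,0,0)$ moves $\xi$ by at most $\theta/\lambda$. The same holds for every $(0,b,0)$. Therefore every commutator $(0,0,a\otimes b)$ moves $\xi$ by at most $4\theta/\lambda$.

Let $A\le M$ be a finite subgroup. Let $T$ be the average of $\pi(0,0,a\otimes b)$ over $a,b\in A$, and let $P$ be the projection onto the vectors fixed by $A\otimes A$. A nontrivial character of $A\otimes A$ is given by a nonzero bilinear form $\omega$. On its eigenspace, $T$ acts by the scalar
\[
\Pr_{a\in A}[\omega(a,\cdot)=0]\le\tfrac12 .
\]
Hence $\|\xi-P\xi\|\le2\|\xi-T\xi\|\le8\theta/\lambda$. As $A$ was arbitrary, every $(0,0,c)$ moves $\xi$ by at most $16\theta/\lambda$.

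Every element of $\Lambda$ has the form $(0,b,0)(a,0,0)(0,0,c)k$, so it moves $\xi$ by at most $18\theta/\lambda<1$. The vector of least norm in the closed convex hull of $\pi(\Lambda)\xi$ is thus nonzero and invariant.
\end{proof}

\section{Proof of Theorem \ref{thm:linear}}\label{sec:linear}

By Proposition \ref{prop:T} and Fact \ref{fact:shalom}, there is a finite system $\widetilde E$ over $S^\pm$ that holds in $\Lambda$ and presents a group with property (T). Define
\[
E=\widetilde E\cup\{r=1\},\qquad\text{where}\quad r=\prod_{i=1}^\Delta[\alpha_i,\beta_i],
\]
and put $\eps_0=h(\widetilde E)/32>0$. The group $\Gamma(E)$ has property (T). It maps onto $K$, so it has infinitely many finite quotients.

We start with a proof sketch. Pairs of codewords in a Tanner code give solutions of $\widetilde E$, and the word $r$ computes their local inner products. If a single inner product is nonzero, then rigidity for $\widetilde E$ makes the graph remote from the solutions of $E$. A counting argument then shows that this one violation can be hidden from any algorithm making few queries.

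\subsection{The inputs}

Fix $n\ge28$. Let $p$ be the largest prime with $4(p^2+p+1)\le n$. Let $Y=\PP^2(\FF_p)$, a transitive $K$-set, and put $m=|Y|$. By Bertrand's postulate, $m>n/16$.

For $x\in\FF_2^{Y\times[\Delta]}$, write $x(y)=(x_i(y))_i\in\FF_2^\Delta$. Define the code
\[
\cC=\bigl\{x:\ x(y)\in C_0\text{ and }(x_i(g_iy))_i\in C_0\text{ for all }y\in Y\bigr\}.
\]
Its codimension is at most $2\kappa m$. Each $x\in\cC$ defines a $K$-equivariant linear map $\hat x\colon M\to\FF_2^Y$, by $\hat x(ke_i)(y)=x_i(k^{-1}y)$.

Given $x,x'\in\cC$, let $\Lambda$ act on $Y\times\FF_2^2$ by $k(y,u,v)=(ky,u,v)$ for $k\in K$, and
\[
(a,b,c)(y,u,v)=\bigl(y,\;u+\hat x'(b)(y),\;v+\hat x(a)(y)\,u+(\hat x\otimes\hat x')(c)(y)\bigr).
\]
Here $(\hat x\otimes\hat x')(a\otimes b)$ is the pointwise product $\hat x(a)\hat x'(b)$. Substitution in the multiplication rule of $N$ shows that this is an action. Add $n-4m$ fixed points, number the vertices in a fixed way, and call the resulting $S$-graph $G_{x,x'}$. It is a solution of $\widetilde E$.

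Define $\sigma_x(x')\in\FF_2^Y$ by $\sigma_x(x')(y)=\langle x(y),x'(y)\rangle$. Then
\[
r(y,u,v)=\bigl(y,u,v+\sigma_x(x')(y)\bigr).
\]

\begin{lem}\label{lem:yesno}
If $\sigma_x(x')=0$ then $G_{x,x'}$ is a solution of $E$. Otherwise it is $\eps_0$-remote.
\end{lem}

\begin{proof}
The first claim is clear. For the second, let $O$ be a connected component on which $r$ acts nontrivially. It projects onto $Y$, so $|O|>n/16$.

Suppose that some injection of $G_{x,x'}$ into a solution $Z$ of $E$ has fewer than $\eps_0n$ faults. Its restriction to $O$ has fewer than $h(\widetilde E)|O|/2$ faults. Both $O$ and $Z$ are solutions of $\widetilde E$. By Lemma \ref{lem:rigid}, $O$ is isomorphic to a component of $Z$. This is impossible, as $r$ acts trivially on $Z$.
\end{proof}

\subsection{Choosing the first codeword}

For $\gamma\in\FF_2^Y$, let $\gamma\cdot x$ be the vector with entries $\gamma(y)x_i(y)$. Thus $\langle\gamma,\sigma_x(z)\rangle=\langle\gamma\cdot x,z\rangle$. We write $|\gamma|$ for the Hamming weight.

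\begin{lem}\label{lem:generic}
There is $x\in\cC$ such that, whenever $|\gamma|\ge m/20$, the Hamming distance from $\gamma\cdot x$ to $\cC^\perp$ exceeds $m$.
\end{lem}

\begin{proof}
Choose $x\in\cC$ uniformly, and fix $\gamma$ with $|\gamma|\ge m/20$. The kernel of the linear map $x\mapsto\gamma\cdot x$ has dimension at most $\Delta(m-|\gamma|)$. So $\gamma\cdot x$ is uniform on a subspace of dimension at least $\Delta m/20-2\kappa m$.

At most $2^{2\kappa m}(e\Delta)^m$ vectors lie within distance $m$ of $\cC^\perp$. Summing over $\gamma$, the probability that $x$ fails is at most
\[
2^{\,m\left(1+4\kappa+\log_2(e\Delta)-\Delta/20\right)} .
\]
This is less than $1$, because $\kappa\le\Delta/1000$ and $\Delta\ge10^4$.
\end{proof}

Fix such an $x$. Let $\cC_*=\{z\in\cC:\sigma_x(z)=0\}$. For $y\in Y$, let
\[
\cC_y=\{z\in\cC:\sigma_x(z)=\mathbf 1_{\{y\}}\},
\]
which is either empty or a coset of $\cC_*$.

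\begin{lem}\label{lem:hide}
Let $Q\subseteq Y\times[\Delta]$ with $|Q|\le m$. For at least $0.9m$ points $y\in Y$, the set $\cC_y$ contains a vector that vanishes on $Q$.
\end{lem}

\begin{proof}
Let $W=\{\sigma_x(z):z\in\cC,\ z|_Q=0\}$. Its orthogonal complement is
\[
W^\perp=\{\gamma:\ \gamma\cdot x\in\cC^\perp+\FF_2^Q\}.
\]
By Lemma \ref{lem:generic}, every vector in $W^\perp$ has weight less than $m/20$. Let $Y_Q$ be the union of the supports of these vectors. A uniform element of $W^\perp$ has expected weight $|Y_Q|/2$, so $|Y_Q|<m/10$. For $y\notin Y_Q$, the vector $\mathbf 1_{\{y\}}$ is orthogonal to $W^\perp$, and therefore lies in $W$.
\end{proof}

\subsection{The lower bound}

We compare two distributions on the graphs $G_{x,x'}$. In $\mathcal D_{\mathrm{yes}}$, the word $x'$ is uniform in $\cC_*$. In $\mathcal D_{\mathrm{no}}$, we first choose $y$ uniformly among the points with $\cC_y\neq\emptyset$, and then choose $x'$ uniformly in $\cC_y$. By Lemma \ref{lem:yesno}, the first distribution is supported on solutions and the second on $\eps_0$-remote graphs.

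Since $x$ is fixed, each query is determined by at most one coordinate of $x'$. So a deterministic algorithm with at most $m$ queries is simulated by a decision tree of depth at most $m$ on the coordinates of $x'$.

Consider a leaf, and let $Q$ be the set of coordinates read on the way to it. Suppose that $z\in\cC_y$ vanishes on $Q$. Translation by $z$ is a bijection $\cC_*\to\cC_y$, and it does not change whether a word reaches this leaf. By Lemma \ref{lem:hide}, the leaf is therefore at least $0.9$ times as likely under $\mathcal D_{\mathrm{no}}$ as under $\mathcal D_{\mathrm{yes}}$.

Sum over the accepting leaves and average over the random choices of the algorithm. Every randomized algorithm with at most $m$ queries satisfies
\[
\Pr_{\mathcal D_{\mathrm{no}}}[\text{accept}]\ge0.9\Pr_{\mathcal D_{\mathrm{yes}}}[\text{accept}] .
\]
So it cannot accept all solutions and reject all $\eps_0$-remote graphs with probability $0.99$. As $m>n/16$, Theorem \ref{thm:linear} follows.\qed

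\begin{rem}
The group $\Gamma(E)$ maps onto $M\rtimes K$. Fix $y\in Y$, with stabilizer $K_y$. Distinct nonzero $z\in\cC$ give distinct subgroups $\{a:\hat z(a)(y)=0\}\rtimes K_y$ of index $2m$. Hence $s_E(n)\ge2^{\Omega(n)}$, in accordance with Theorem \ref{thm:positive}.
\end{rem}

\subsection{A hyperbolic example}

\begin{prop}\label{prop:hyp}
There are a finite system $E'$ and $\eps'>0$ such that $\Gamma(E')$ is a hyperbolic group with property \textup{(T)}, and $q_{E'}(\eps',n)>n/16$ for all $n\ge28$.
\end{prop}

\begin{proof}
Ollivier and Wise \cite{OW} prove that every finitely presented group is a quotient of a hyperbolic group by a normal subgroup with property (T). Write $\Gamma(E)=\Gamma'/R$ in this way. Then $\Gamma'$ has property (T), being an extension of two such groups. Let $E'$ be a finite presentation of $\Gamma'$ on $S\cup T$, where $T$ is a finite generating set of $R$.

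Turn an $S$-graph $G$ into an $(S\cup T)$-graph $G'$ by letting $T$ act trivially. If $G$ is a solution of $E$ then $G'$ is a solution of $E'$.

Suppose that $G'$ injects into a solution $Z$ of $E'$ with fewer than $\eps'n$ faults. All but fewer than $\eps'n$ vertices land in the fixed set $Z^R$, which is a solution of $E$. Send the remaining vertices to new fixed points. This injects $G$ into a solution of $E$ with fewer than $(2d+1)\eps'n$ faults. So for $\eps'=\eps_0/(2d+1)$, an $\eps_0$-remote $G$ gives an $\eps'$-remote $G'$, and Theorem \ref{thm:linear} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:undecidable}}\label{sec:undecidable}

\begin{fact}[\cite{BW}]\label{fact:BW}
There is no algorithm that decides, given a finite presentation, whether the group it presents has a nontrivial finite quotient.
\end{fact}

Let $E$, $S$ and $\eps_0$ be as in Theorem \ref{thm:linear}. Given a finite presentation $\Pi=\langle z_1,\dots,z_l\mid R\rangle$, take a new letter $t$ and put
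\[
w=\prod_{i=1}^lt^iz_it^{-i}.
\]
Define a system over the alphabet $S\cup\{z_1,\dots,z_l,t\}$ by
\[
F_\Pi=E\cup R\cup\bigl\{[s,\,ws'w^{-1}]=1: s,s'\in S\bigr\}.
\]
It is computable from the presentation. We take $(F_j)$ to be the systems $F_\Pi$, as $\Pi$ runs over all finite presentations. By Fact \ref{fact:BW}, it remains to prove the next two lemmas.

\begin{lem}
If $\Pi$ has no nontrivial finite quotient, then $F_\Pi$ is testable with $O_\Pi(1/\eps)$ queries.
\end{lem}

\begin{proof}
Let $A$ be the abelianization of $\Gamma(E)$. It is finite, by property (T). In a solution of $F_\Pi$, each $z_i$ acts trivially. Hence so does $w$, and the letters of $S$ commute. So the solutions are exactly the graphs in which the $z_i$ act trivially, $S$ defines an action of $A$, and $t$ is arbitrary.

Call a vertex \emph{good} if it is fixed by all $z_i$ and its $S$-component is an $A$-set. This can be checked with at most $l+d|A|$ queries. Suppose that a fraction $\rho$ of the vertices is not good. Make every $z_i$ trivial, and make $S$ act trivially on the components that are not $A$-sets. This gives a solution at distance at most $(d+l)\rho$. It therefore suffices to check $O_\Pi(1/\eps)$ random vertices.
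\end{proof}

\begin{lem}
If $\Pi$ has a nontrivial finite quotient, then there are $\eps,c>0$ such that $q_{F_\Pi}(\eps,n)\ge cn$ for all large $n$.
\end{lem}

\begin{proof}
Let $Q_0$ be such a quotient. Some $z_i$ is nontrivial in $Q_0$, so $w\ne1$ in $Q_0*\langle t\rangle$. This free product is residually finite. Hence $\Pi*\langle t\rangle$ has a finite quotient $Q$ in which $w\ne1$.

Let $n'=\lfloor n/|Q|\rfloor\ge28$. Given an $S$-graph $G$ on $[n']$, define a graph $G^+$ on $Q\times[n']$ as follows. The letters $z_i$ and $t$ act by left multiplication on $Q$. The letters of $S$ act as in $G$ on $\{1\}\times[n']$, and trivially elsewhere. Add fixed points to reach $n$ vertices.

The permutation $ws'w^{-1}$ is supported on $\{w\}\times[n']$, so it commutes with every $s\in S$. Thus $G^+$ is a solution of $F_\Pi$ whenever $G$ is a solution of $E$.

Every solution of $F_\Pi$ is a solution of $E$ once the other letters are forgotten. So if $G$ is $\eps_0$-remote then $G^+$ is $\eps_0/(2|Q|)$-remote. A query to $G^+$ costs at most one query to $G$. By Theorem \ref{thm:linear},
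\[
q_{F_\Pi}\bigl(\eps_0/(2|Q|),\,n\bigr)>n'/16 .\qedhere
\]
\end{proof}

\section{Analysis of the \texttt{Walk and Embed} algorithm}\label{sec:WE}

Here we prove Theorem \ref{thm:positive}, so $E$ is now any system with $h(E)>0$. By Cheeger's inequality, there is $L=O_E(\log n)$ with the following property. For every connected solution $Y$ with at most $n^2$ vertices, and for a random word $w$ of length $L-1$ or $L$,
\begin{equation}\label{eq:mix}
\Bigl|\Pr[wy=z]-\frac1{|Y|}\Bigr|\le\frac1{n|Y|}\qquad(y,z\in Y).
\end{equation}
Put
\[
\delta=\min\Bigl(\frac{\eps}{20d},\frac1{100}\Bigr),\qquad
\eta=\frac{\delta^2}{24d(L+1)},\qquad
k=\Bigl\lceil\frac2\delta\log\frac{2000}\delta\Bigr\rceil,
\]
\[
t=2\Bigl\lceil\sqrt{32\,n\log\bigl(2000k^2n\,s_E(n)\bigr)/\eta}\,\Bigr\rceil .
\]
If $n<k$ or $n<t$, we read the whole input. Otherwise we run \texttt{Walk and Embed}. In both cases the number of queries is within the stated bound. It remains to prove soundness when $n\ge\max(k,t)$. Note that then $n\ge1/\delta\ge100$.

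Fix an input $G$ with vertex set $V=[n]$. From now on, $w$ is a random word of length $L$, and a \emph{model} is a connected solution with at most $n$ vertices. Write $\nu_x$ for the law of $wx$, and $U_C$ for the uniform distribution on a set $C$.

\begin{defn}
Let $Y$ be a model, $y\in Y$ and $x\in V$. A partial injection $f$ from $Y$ to $V$ \emph{tracks $(y,x)$ with error $\theta$} if $\Pr[f(wy)=wx]\ge1-\theta$.
\end{defn}

\subsection{Collisions rule out wrong models}

\begin{lem}\label{lem:collide}
Let $\pi$ be a distribution on $Y\times V$, where $|Y|\le n$. Assume that the $Y$-marginal of each point is within a factor $1\pm0.01$ of $1/|Y|$. Assume also that the graph of every partial injection has mass less than $1-\eta$. Then $t$ independent samples from $\pi$ form the graph of a partial injection with probability at most $2\exp(-\eta t^2/(128n))$.
\end{lem}

\begin{proof}
Two pairs \emph{conflict} if they agree in exactly one coordinate. Call a pair \emph{exposed} if the pairs conflicting with it have total mass at least $1/(4|Y|)$. A pair that is not exposed has mass greater than $1/(2|Y|)$, so no two such pairs conflict. They therefore form the graph of a partial injection, and the exposed pairs have total mass greater than $\eta$.

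Suppose that the samples so far have no conflict and include $l$ distinct exposed pairs. Any pair conflicts with at most two of these. So the next sample creates a conflict with probability at least $l/(8|Y|)$. Moreover, if $l\le\eta|Y|/4$, then the next sample is a new exposed pair with probability at least $\eta-2l/|Y|\ge\eta/2$.

Consider the first $t/2$ samples. By Chernoff's bound, except with probability $e^{-\eta t/32}$, they either contain a conflict or give $l\ge\min(\eta t/8,\,\eta|Y|/4)$. In the latter case, each further sample creates a conflict with probability at least $\eta t/(64n)$, since $t\le n$. The probability of no conflict is thus at most $e^{-\eta t/32}+e^{-\eta t^2/(128n)}$.
\end{proof}

\begin{lem}\label{lem:event}
For any $x_1,\dots,x_k$, the following holds with probability at least $0.999$ over the walks. Let $\iota$ be any embedding of the explored subgraph in a solution with $n$ vertices. If $\iota(x_j)$ and $\iota(x_{j'})$ lie in the same component $Y$, where possibly $j=j'$, then a single partial injection tracks both $(\iota(x_j),x_j)$ and $(\iota(x_{j'}),x_{j'})$ with error $2\eta$.
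\end{lem}

\begin{proof}
Up to isomorphism, there are at most $n\,s_E(n)$ triples $(Y,y,y')$ consisting of a model and two of its vertices. Fix such a triple and indices $j,j'$, with $y=y'$ if $j=j'$. Let $\pi$ be the average of the laws of $(wy,wx_j)$ and $(wy',wx_{j'})$.

If the graph of some partial injection has $\pi$-mass at least $1-\eta$, then it tracks both pairs with error $2\eta$. Suppose that there is no such injection. For each $i\le t$, choose by a fair coin the $i$-th walk from $x_j$ or the $i$-th walk from $x_{j'}$. This gives $t$ independent samples from $\pi$. An embedding that sends $x_j,x_{j'}$ to $y,y'$ can exist only if these samples have no conflict.

By \eqref{eq:mix}, Lemma \ref{lem:collide} applies. The claim follows from the choice of $t$ and a union bound over the triples and the indices.
\end{proof}

\subsection{Charts}

A \emph{chart} is a model $Y$ with a partial injection $f$ from $Y$ to $V$ such that, for each $s\in S^\pm$, at most a fraction $\delta^2/(L+1)$ of the vertices of $Y$ is not $s$-faithful. Its \emph{core} is
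\[
C(f)=\{f(z): f\text{ tracks }(z,f(z))\text{ with error }\delta\}.
\]

\begin{lem}\label{lem:chart}
\begin{enumerate}
\item If $f$ tracks some $(y,x)$ with error $2\eta$, then $(Y,f)$ is a chart.
\item Every chart satisfies $|C(f)|\ge(1-\delta)|Y|$.
\item If a chart tracks $(y,x)$ with error $\delta$, then $\dTV(\nu_x,U_{C(f)})\le3\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $w=s'w'$, where $s'$ is a random letter, and fix $s\in S^\pm$. Conditioning on $s'=1$ and on $s'=s$, we see that
\[
f(w'y)=w'x\qquad\text{and}\qquad f(sw'y)=sw'x
\]
both hold with probability at least $1-(2+4d)2\eta\ge1-12d\eta$. When they do, $w'y$ is $s$-faithful. By \eqref{eq:mix}, the fraction of vertices that are not $s$-faithful is at most $24d\eta=\delta^2/(L+1)$.

(2) Start the walk at a uniform vertex $z$ of $Y$. Its position is then uniform at every step. With probability at least $1-\delta^2$, the vertex $z$ is in the domain of $f$ and every step is faithful, so that $f(wz)=wf(z)$. Now apply Markov's inequality.

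(3) By \eqref{eq:mix} and (2), the law of $wy$ is within $2\delta$ of the uniform distribution on $f^{-1}(C(f))$. Also $wx=f(wy)$ with probability at least $1-\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:positive}}

Let $G$ be $\eps$-far. Call $x\in V$ \emph{good} if some partial injection from some model tracks some $(y,x)$ with error $2\eta$.

Suppose first that more than $\delta n$ vertices are not good. With probability at least $0.999$, one of them is sampled. The algorithm then rejects, provided that the event of Lemma \ref{lem:event} holds. So we may assume that at most $\delta n$ vertices are not good.

\subsubsection*{The cores cover most of $G$}
Choose a maximal family of charts $(Y_i,f_i)$ with pairwise disjoint cores $C_i$, and let $A=\bigcup_iC_i$. By Lemma \ref{lem:chart}(2),
\begin{equation}\label{eq:total}
\sum_i|Y_i|\le\frac n{1-\delta}\le(1+2\delta)n .
\end{equation}
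Let $x$ be good, with chart $f$. By maximality, $C(f)$ shares a vertex $x'$ with some $C_i$. Apply Lemma \ref{lem:chart}(3) to $x$ and $f$, to $x'$ and $f$, and to $x'$ and $f_i$. This gives $\dTV(\nu_x,U_{C_i})\le9\delta$, so $\nu_x(A)\ge1-9\delta$. The average of $\nu_x$ over all $x\in V$ is $U_V$. Hence $|A|\ge(1-10\delta)n$.

\subsubsection*{The large charts do not fit}
Call $i$ \emph{large} if $|Y_i|\ge\delta n$. We claim that
\begin{equation}\label{eq:overflow}
\sum_{i\text{ large}}|Y_i|>n .
\end{equation}
Suppose not. Discard charts that are not large, one at a time, until the total size is at most $n$. By \eqref{eq:total}, the discarded models have total size at most $3\delta n$. So the remaining cores cover at least $(1-13\delta)n$ vertices.

We build a solution $Z$ on $V$. Place each remaining $Y_i$ so that $f_i^{-1}(C_i)$ goes to $C_i$ by $f_i$, and its other vertices go to unused vertices outside the remaining cores. There is enough room, since the total size is at most $n$. Make all other vertices fixed points.

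Let $s\in S$ and $x=f_i(z)\in C_i$. Then $s_Zx=s_Gx$ whenever $z$ is $s$-faithful and $f_i(sz)\in C_i$. So $s_Z$ and $s_G$ differ on at most $13\delta n+2\delta n$ vertices. Thus $d^{\mathrm H}(G,Z)\le15d\delta<\eps$, a contradiction. This proves \eqref{eq:overflow}.

\subsubsection*{The algorithm detects this}
There are at most $2/\delta$ large indices, and each large core has at least $\delta n/2$ vertices. So with probability at least $0.999$, every large $C_i$ contains a sampled vertex, which we denote by $v_i$. Assume this and the event of Lemma \ref{lem:event}. Suppose that the algorithm accepts, by means of an embedding $\iota$ in a solution $Z$ with $n$ vertices. Let $Y_i'$ be the component of $Z$ containing $\iota(v_i)$.

We first show that $|Y_i'|=|Y_i|$. Some $f$ tracks $(\iota(v_i),v_i)$ with error $2\eta\le\delta$, and $f_i$ tracks $(f_i^{-1}(v_i),v_i)$ with error $\delta$. So the walk in $Y_i\times Y_i'$ that starts at $(f_i^{-1}(v_i),\iota(v_i))$ ends in the graph of $f^{-1}f_i$ with probability at least $0.98$. By \eqref{eq:mix}, this graph occupies more than half of the component of the starting point. Lemma \ref{lem:rigid}(1) gives $Y_i\cong Y_i'$.

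Next, suppose that $Y_i'=Y_{i'}'$ for distinct large $i,i'$. Then one chart tracks both $v_i$ and $v_{i'}$, so $\dTV(\nu_{v_i},\nu_{v_{i'}})\le6\delta$. Hence $\dTV(U_{C_i},U_{C_{i'}})\le12\delta<1$, although $C_i$ and $C_{i'}$ are disjoint. So the components $Y_i'$ are distinct.

By \eqref{eq:overflow}, $Z$ has more than $n$ vertices, which is absurd. The algorithm therefore rejects with probability at least $0.998$.\qed

\section{Proof of Theorem \ref{thm:SL3}}\label{sec:SL3}

The upper bound was deduced in Section \ref{sec:intro}. For the lower bound, put $\eps_1=h(E_3)/4$. Let $P$ be large and let $H=P^{3/4}$. By the prime number theorem, some interval of length at most $H$ in $[P,2P]$ contains $\Omega(H/\log P)$ primes. Split them into a lower half $\cP_0$ and an upper half $\cP_1$.

Let $Y_p=\PP^2(\FF_p)$ and $n=\max_{p\in\cP_0}|Y_p|$. Then $n=\Theta(P^2)$, and $\bigl||Y_p|-n\bigr|=O(PH)$ for all $p\in\cP_0\cup\cP_1$.

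For $p\in\cP_0$, let $G_p$ be $Y_p$ together with $n-|Y_p|$ fixed points. This is a solution. For $p\in\cP_1$, obtain $G_p$ by deleting $|Y_p|-n$ vertices from $Y_p$ and completing the resulting partial permutations arbitrarily. Call the deleted vertices and their neighbours \emph{exceptional}. There are $O(PH)$ of them.

For $p\in\cP_1$, the graph $G_p$ is $\eps_1$-far. Indeed, a solution at distance less than $\eps_1$ would receive a partial injection from $Y_p$ that is defined on $n$ vertices and has at most $\eps_1n+O(PH)<h(E_3)n/2$ faults. By Lemma \ref{lem:rigid}, this solution would contain a copy of $Y_p$, which has more than $n$ vertices.

Let $\mathcal D_i$ be the law of $G_p$, for a uniform $p\in\cP_i$ and a uniform numbering of its vertices by $[n]$. Fix a deterministic algorithm that makes $q\le P^{1/4}/\log P$ queries. We compare both distributions with an \emph{ideal oracle}.

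The oracle attaches a pair $(j,g)$, with $g\in\SL_3\ZZ$, to each element of $[n]$ seen so far. When the algorithm queries an unseen element, that element becomes a new \emph{root} $(j,1)$. A query for $s$ at $(j,g)$ is answered by the element attached to $(j,sg)$, if there is one. Otherwise it is answered by a uniform unseen element, to which $(j,sg)$ is then attached.

Fix an ideal transcript with $v\le2q$ seen elements and $a\le q$ roots. Its probability is at most $n^a(n-v)!/n!$. Call $\xi\in Y_p^a$ \emph{generic} if the map $(j,g)\mapsto g\xi_j$ is injective on the seen pairs and avoids the exceptional vertices. Each generic $\xi$ determines a set of numberings, of probability $(n-v)!/n!$, that produce this transcript. Distinct $\xi$ give disjoint sets. So the ratio of the probability of the transcript under $\mathcal D_i$ to its ideal probability is at least
\begin{equation}\label{eq:ratio}
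\bigl(1-O(qH/P)\bigr)\cdot\Pr_{p,\xi}[\xi\text{ is generic}],
\end{equation}
where $p\in\cP_i$ and $\xi\in Y_p^a$ are uniform.

An exceptional vertex is met with probability $O(qH/P)$. Pairs with different roots collide with total probability $O(q^2/P^2)$. Now let $(j,g)$ and $(j,g')$ be distinct seen pairs. The matrix $g^{-1}g'$ is not scalar, and its entries are at most $2^{2q}$ in absolute value. So it becomes scalar modulo at most $2q+1$ primes. For any other $p$, it fixes at most $p+2$ points of $Y_p$. Altogether,
\[
\Pr_{p,\xi}[\xi\text{ is not generic}]=O\Bigl(\frac{qH}P+\frac{q^2}P+\frac{q^3\log P}H\Bigr)=o(1).
\]

Thus \eqref{eq:ratio} is $1-o(1)$, uniformly in the transcript. Under both $\mathcal D_0$ and $\mathcal D_1$, the law of the transcript is within $o(1)$ of the ideal law in total variation. By averaging, no randomized algorithm with $q$ queries distinguishes the two distributions. Hence
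\[
q_{E_3}(\eps_1,n)>P^{1/4}/\log P=\Omega(n^{1/8}/\log n).
\]
As $P$ was arbitrary, this holds for infinitely many $n$.\qed

\end{document}
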